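\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\HH{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\HS{\mathrm{HS}}
\def\tr{\mathrm{tr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Quantum ergodicity in infinite volume]{Quantum ergodicity on parabolic surfaces and other manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Shnirelman's quantum ergodicity theorem holds on every complete Riemannian manifold with ergodic geodesic flow. The volume may be infinite, and nothing is assumed about the ends or the nature of the spectrum. As in Hopf's ergodic theorem, the conclusion concerns ratios. A converse holds for quasimodes and gives a new characterization of parabolic Riemann surfaces. On hyperbolic manifolds we bound the rate of equidistribution in terms of the Poincar\'e series. We deduce that a symmetric flute surface, or a hyperbolic $3$-manifold with finitely generated fundamental group, is quantum ergodic if and only if its covering group is of the first kind.
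\end{abstract}

\maketitle

\section{Introduction}

Let $X=\HH^2/\Gamma$ be a Riemann surface with its complete hyperbolic metric. It is called {\it parabolic} when it carries no Green's function. By work of Hopf, Tsuji and Sullivan (see \cite{Nicholls,Sullivan}), each of the following conditions characterizes this class:
\begin{itemize}
\item ergodicity of the geodesic flow for the Liouville measure,
\item divergence of the Poincar\'e series of $\Gamma$ at the exponent $1$, and
\item recurrence of Brownian motion.
\end{itemize}

Many parabolic surfaces of infinite area are known explicitly. The $\Z$-covers and $\Z^2$-covers of closed surfaces are classical examples (see Rees \cite{Rees}). Basmajian, Hakobyan and \v Sari\'c \cite{BHS} found sufficient conditions on the Fenchel-Nielsen parameters. Pandazis and \v Sari\'c \cite{PS} showed that flute surfaces with twists in $\{0,\frac12\}$, and some other symmetric surfaces, are parabolic as soon as $\Gamma$ is of the first kind. Further families appear in \cite{BDS,HPS}.

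The Green's function belongs to the theory of the Laplacian at frequency zero, whereas the geodesic flow governs high frequencies. We ask what ergodicity means at high frequency. On a closed manifold the answer is the quantum ergodicity theorem of Shnirelman \cite{Sh}, Zelditch \cite{Z87} and Colin de Verdi\`ere \cite{CdV}: almost all eigenfunctions equidistribute. Zelditch \cite{Z91} extended it to hyperbolic surfaces of finite area, and Bonthonneau and Zelditch \cite{BZ} to manifolds of finite volume with finitely many hyperbolic cusps. The high-frequency results in infinite volume, due to Guillarmou and Naud \cite{GN}, Dyatlov and Guillarmou \cite{DG} and Ingremeau \cite{Ing}, concern the opposite situation where almost every geodesic escapes. All of these extensions use the scattering theory of a model end. We know of no earlier quantum ergodicity theorem for an ergodic flow of infinite measure. In that case the injectivity radius may tend to zero, the topology may be infinite, and the spectral type is usually unknown.

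Let $M$ be a connected complete Riemannian manifold of dimension $n\geq2$, without boundary, with Laplacian $\Delta\geq0$. An {\it eigenfunction expansion} of $M$ is a measurable family of smooth functions $\psi_\omega$ and numbers $\lambda_\omega\geq0$, indexed by a $\sigma$-finite measure space $(\Omega,\rho)$, such that
$$
\Delta\psi_\omega=\lambda_\omega^2\psi_\omega,\qquad \|f\|^2=\int_\Omega|\la f,\psi_\omega\ra|^2\,d\rho(\omega)\quad\text{for all }f\in C_c^\infty(M).
$$
The $\psi_\omega$ need not be in $L^2$. Expansions always exist (Lemma A.1). Orthonormal eigenbases are examples, and so is the expansion of a finite area surface in $L^2$ eigenfunctions and Eisenstein series. A measurable set $E\subset\Omega$ has {\it density zero} if
$$
\int_{E\cap\{\lambda_\omega\leq\Lambda\}}\|\psi_\omega\|^2_{L^2(K)}\,d\rho=o(\Lambda^n)\quad\text{for every compact }K\subset M.
$$
For comparison, if $E=\Omega$ and $K$ is a ball, the integral is asymptotic to $c_n\vol(K)\Lambda^n$, where $(2\pi)^nc_n$ is the volume of the unit ball of $\R^n$.

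Let $\Psi^k$ denote the classical pseudodifferential operators of order $k$ with compactly supported kernel. We view the principal symbol $\sigma_A$ as a function on the unit tangent bundle $T^1M$, which carries the Liouville measure $m$. The main result is the following (see Section 4.1).

\begin{theorem}\label{thm:main}
Let $M$ be a complete Riemannian manifold, of finite or infinite volume, with ergodic geodesic flow. For every eigenfunction expansion of $M$ there is a set $E$ of density zero such that
$$
\frac{\la A\psi_\omega,\psi_\omega\ra}{\la B\psi_\omega,\psi_\omega\ra}\longrightarrow\frac{\int\sigma_A\,dm}{\int\sigma_B\,dm}\qquad\text{as }\lambda_\omega\to\infty,\ \omega\notin E,
$$
for all $A,B\in\Psi^0$ with $\int\sigma_B\,dm\neq0$. In particular, in the same limit,
$$
\frac{\int_U|\psi_\omega|^2}{\int_{U'}|\psi_\omega|^2}\longrightarrow\frac{\vol(U)}{\vol(U')}
$$
for all non-empty bounded open sets $U,U'$ whose boundaries have measure zero.
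\end{theorem}

It is convenient to work with the mean deviation
$$
\D_\Lambda(A)=\frac1{c_n\Lambda^n}\int_{\lambda_\omega\leq\Lambda}|\la A\psi_\omega,\psi_\omega\ra|\,d\rho .
$$
We call an expansion {\it quantum ergodic} if $\D_\Lambda(A)\to0$ for all $A\in\Psi^0$ with $\int\sigma_A\,dm=0$. This is equivalent to the conclusion of Theorem \ref{thm:main}. We call $M$ quantum ergodic if all of its expansions are.

For a converse we allow {\it quasimode bases}. These are orthonormal bases of $L^2(M)$ whose elements have frequencies in intervals of length tending to zero (Definition \ref{def:quasi}). On closed manifolds, converses that involve nearly equal frequencies go back to Sunada and Zelditch (see \cite{Sunada,Zsurvey}). We obtain (see Section 4.2)

\begin{theorem}\label{thm:converse}
The geodesic flow of a complete Riemannian manifold is ergodic if and only if every quasimode basis is quantum ergodic. A hyperbolic manifold $X$ is parabolic if and only if $\D_\Lambda(a)\to0$ for every quasimode basis and every $a\in C_c^\infty(X)$ of integral zero.
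\end{theorem}

For groups of the second kind, equidistribution already fails for exact eigenfunctions (Theorem \ref{thm:second}). Together with Theorem \ref{thm:main}, this settles quantum ergodicity for the surfaces of \cite{PS} and for finitely generated Kleinian groups.

\begin{corollary}\label{cor:symmetric}
Let $X$ be a flute surface with twists in $\{0,\frac12\}$, an end symmetric surface as in Theorem \ref{thm:PS}, or a hyperbolic $3$-manifold with finitely generated fundamental group. Then $X$ is quantum ergodic if and only if its covering group is of the first kind. In particular, a half-twist flute surface with increasing cuff lengths $\ell_k$ is quantum ergodic if and only if
\begin{equation}\label{eq:series}
\sum_{k=1}^\infty e^{-(\ell_k-\ell_{k-1}+\cdots+(-1)^{k-1}\ell_1)/2}=\infty .
\end{equation}
\end{corollary}

We do not know whether a non-parabolic surface of the first kind can be quantum ergodic for exact eigenfunctions.

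The speed at which the Poincar\'e series diverges controls the speed of equidistribution. For a hyperbolic manifold $X=\HH^n/\Gamma$, a point $o\in\HH^n$ and $T\geq1$, put
$$
Z(T)=\sum_{\gamma\in\Gamma}e^{-(n-1+\frac1T)\,d(o,\gamma o)}.
$$
Thus $X$ is parabolic exactly when $Z(T)\to\infty$. We prove (see Section 5.1)

\begin{theorem}\label{thm:rate}
Let $X=\HH^n/\Gamma$ be any hyperbolic manifold and let $a\in C_c^\infty(X)$ have integral zero. There is $C=C(X,o,a)$ such that, for every eigenfunction expansion and all $\Lambda\geq3$,
$$
\D_\Lambda(a)\leq\frac{C}{\sqrt{Z(\log\Lambda)}}.
$$
\end{theorem}

For closed manifolds $Z(T)\asymp T$, and we recover the rate $(\log\Lambda)^{-1/2}$ of Zelditch \cite{Z94}. We get $(\log\Lambda)^{-1/4}$ for $\Z$-covers, $(\log\log\Lambda)^{-1/2}$ for $\Z^2$-covers, and rates in terms of cuff lengths for flute surfaces (Corollary \ref{cor:rates}).

We end with a word on the method. The usual proof of quantum ergodicity combines the mean ergodic theorem with the Cauchy-Schwarz inequality over all states of frequency at most $\Lambda$. Neither step survives in infinite volume. The number of states is infinite, and time averages tend to zero in $L^2$ whatever the mean of the observable. We work instead with the $L^1$ norm of symbols and the trace norm of operators. Ergodicity says precisely that derivatives along the flow are $L^1$-dense in the functions of integral zero. Such a derivative quantizes to a commutator with $\Delta$, which has zero expectation in every eigenfunction. Only compactly supported operators occur, so no knowledge of the ends is needed. As in \cite{BZ,DG}, we use first moments, and we control generalized eigenfunctions by Hilbert-Schmidt norms as in \cite{DG}. The main new estimate behind Theorem \ref{thm:rate} is the bound $Z(T)^{-1/2}$ for the $L^1$ norm of a time average of length $T$. The standard analytic facts that we need are adapted to complete manifolds in the Appendix.

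\section{Parabolic manifolds and their Laplacians}

We normalize $m$ so that it projects to the Riemannian volume. The geodesic flow is denoted by $g_t$ and its generator by $V$. The flow is {\it ergodic} if every bounded measurable invariant function is constant almost everywhere. A hyperbolic manifold is a quotient of $\HH^n$ by a torsion-free discrete group $\Gamma$ of orientation preserving isometries. The group is of the {\it first kind} if its limit set is the whole sphere, and of the {\it second kind} otherwise.

\begin{theorem}[\cite{Nicholls,Sullivan}]\label{thm:HTS}
Let $X=\HH^n/\Gamma$. If $\sum_\gamma e^{-(n-1)d(o,\gamma o)}=\infty$, then $X$ is parabolic and its geodesic flow is ergodic. Otherwise $X$ has a Green's function, and almost every geodesic eventually leaves every compact set in both directions.
\end{theorem}

A {\it flute surface} is built from a sequence of pairs of pants glued in a row along cuffs $\alpha_k$ of lengths $\ell_k$, all other boundary components being cusps. If the union is incomplete, a half-plane or a funnel is attached. Twists are measured as fractions of the cuff length, and a {\it half-twist} flute has all twists equal to $\frac12$. A surface with finitely many ends, each accumulated by genus, is {\it end symmetric} if each end has a reflection exchanging its front and back (see \cite[Section 4.2]{PS}).

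\begin{theorem}[\cite{PS}]\label{thm:PS}
Let $X=\HH^2/\Gamma$ be a flute surface with twists in $\{0,\frac12\}$, or an end symmetric surface in which the pants curves that cut off handles, and those inside the handles, have lengths bounded away from $0$ and $\infty$. Then parabolicity of $X$ is equivalent to $\Gamma$ being of the first kind. For a half-twist flute with increasing cuff lengths, both are equivalent to \eqref{eq:series}.
\end{theorem}

Since $M$ is complete, $\Delta$ is essentially self-adjoint on $C_c^\infty(M)$. Let $\Pi_\Lambda$ be the spectral projection of $\sqrt\Delta$ for $[0,\Lambda]$. We write $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\tr}$ for the Hilbert-Schmidt and trace norms, and we often omit the index $\omega$. The letter $\chi$ denotes a function in $C_c^\infty(M)$ with values in $[0,1]$ that equals $1$ on a sufficiently large compact set. It may change from line to line.

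By Lemma A.1, every expansion satisfies
\begin{equation}\label{eq:HS}
\int_{\lambda\leq\Lambda}\|B\psi\|^2\,d\rho=\|B\Pi_\Lambda\|_{\HS}^2=\Tr(B^*B\Pi_\Lambda),\qquad B\in\Psi^k.
\end{equation}
Proposition A.3 is the local Weyl law
\begin{equation}\label{eq:Weyl}
\Tr(A\Pi_\Lambda)=c_n\Lambda^n\Big(\int\sigma_A\,dm+o(1)\Big),\qquad A\in\Psi^0.
\end{equation}
We also use two standard bounds.
\begin{itemize}
\item[(P1)] If $R\in\Psi^0$ and $\sup|\sigma_R|<\eps$, then $R=R_0+S$ with $\|R_0\|\leq\eps$ and $S$ smoothing. If the kernel of $R$ is supported in $K\times K$, those of $R_0$ and $S$ can be supported in $K'\times K'$, for any neighborhood $K'$ of $K$.
\item[(P2)] If $R\in\Psi^1$, then $\|R\Pi_\Lambda\|\leq(\sup|\sigma_R|+o(1))\Lambda$ and $\|R\Pi_\Lambda\|_{\HS}=O(\Lambda^{1+n/2})$.
\end{itemize}
The first part of (P2) follows from G\aa rding's inequality. The second follows from \eqref{eq:HS}, \eqref{eq:Weyl} and the elliptic estimate $\|R\psi\|\leq C(1+\lambda)\|\chi\psi\|$.

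\begin{definition}\label{def:quasi}
Let $0<r_1<r_2<\cdots$ satisfy $r_k\to\infty$ and $r_k-r_{k-1}\to0$. Put $Q_1=\Pi_{r_1}$ and $Q_k=\Pi_{r_k}-\Pi_{r_{k-1}}$. A quasimode basis is a union of orthonormal bases of the ranges of the $Q_k$. An element of the range of $Q_k$ is assigned the frequency $\lambda=r_k$.
\end{definition}

For a quasimode basis we define $\D_\Lambda$ and quantum ergodicity as before, with $\rho$ the counting measure. The first equality of \eqref{eq:HS} then becomes the inequality $\leq$.

\section{Mean deviation and invariant functions of the geodesic flow}

For $a\in C_c^\infty(T^1M)$ define
$$
\|a\|_*=\sup\Big\{\Big|\int aF\,dm\Big|:\ |F|\leq1,\ F\circ g_t=F\text{ a.e. for every }t\Big\}.
$$
If the flow is ergodic, then $\|a\|_*=|\int a\,dm|$. The next inequality needs no assumption on the flow. For related results on closed manifolds, see Rivi\`ere \cite{Riv}.

\begin{theorem}\label{thm:upper}
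For every eigenfunction expansion or quasimode basis of $M$, and every $A\in\Psi^0$,
$$
\limsup_{\Lambda\to\infty}\D_\Lambda(A)\leq\|\sigma_A\|_* .
$$
\end{theorem}

The proof rests on two lemmas, both valid for expansions and for quasimode bases.

\begin{lemma}\label{lem:L1}
If $A\in\Psi^0$, then $\limsup_{\Lambda\to\infty}\D_\Lambda(A)\leq\|\sigma_A\|_{L^1}$.
\end{lemma}

\begin{proof}
For $\delta>0$ choose $B_1,B_2\in\Psi^0$ with symbols
$$
b_1=\sigma_A(|\sigma_A|^2+\delta)^{-1/4},\qquad b_2=\chi\,(|\sigma_A|^2+\delta)^{1/4}.
$$
Then $R=A-B_2^*B_1$ lies in $\Psi^{-1}$, and
$$
|\la A\psi,\psi\ra|\leq\|B_1\psi\|\,\|B_2\psi\|+\|R\psi\|\,\|\chi\psi\|.
$$
Integrate and apply the Cauchy-Schwarz inequality, \eqref{eq:HS} and \eqref{eq:Weyl}. Since the symbol of order zero of $R$ vanishes, we get $\limsup\D_\Lambda(A)\leq\|b_1\|_{L^2}\|b_2\|_{L^2}$. The right side tends to $\|\sigma_A\|_{L^1}$ as $\delta\to0$.
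\end{proof}

\begin{lemma}\label{lem:comm}
If $B\in\Psi^{-1}$, then $\D_\Lambda([\Delta,B])\to0$.
\end{lemma}

\begin{proof}
Put $\psi'=(\Delta-\lambda^2)\psi$. Since $B\psi\in C_c^\infty(M)$, integration by parts gives
\begin{equation}\label{eq:comm}
\la[\Delta,B]\psi,\psi\ra=\la B\psi,\psi'\ra-\la\psi',B^*\psi\ra .
\end{equation}
For an expansion this is zero.

For a quasimode basis let $\delta_k=r_k-r_{k-1}$, with $r_0=0$. Then $\|\chi(\Delta-r_k^2)Q_k\|_{\HS}\leq2r_k\delta_k\|\chi Q_k\|_{\HS}$. Hence the sum of the absolute values of \eqref{eq:comm} over the basis of the range of $Q_k$ is at most
$$
2\delta_k\,\|\chi Q_k\|_{\HS}\cdot r_k\big(\|BQ_k\|_{\HS}+\|B^*Q_k\|_{\HS}\big).
$$
We have $\sum_{r_k\leq\Lambda}\|\chi Q_k\|_{\HS}^2=O(\Lambda^n)$. Since $B^*B\Delta\in\Psi^0$, we also have
$$
\sum_{r_k\leq\Lambda}r_{k-1}^2\|BQ_k\|^2_{\HS}\leq\Tr(B^*B\Delta\Pi_\Lambda)=O(\Lambda^n),
$$
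and likewise for $B^*$. As $\delta_k\to0$ and $r_k/r_{k-1}\to1$, the Cauchy-Schwarz inequality shows that the total over $r_k\leq\Lambda$ is $o(\Lambda^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $b\in C_c^\infty(T^1M)$. Extend it homogeneously of degree $0$ and choose $B\in\Psi^{-1}$ with principal symbol $b/(2|\xi|)$. Then $i[\Delta,B]\in\Psi^0$ has principal symbol $\{|\xi|^2,b/(2|\xi|)\}=Vb$. Writing $A=(A-i[\Delta,B])+i[\Delta,B]$ and using the two lemmas, we obtain
$$
\limsup_{\Lambda\to\infty}\D_\Lambda(A)\leq\inf_{b\in C_c^\infty(T^1M)}\|\sigma_A-Vb\|_{L^1}.
$$
By the Hahn-Banach theorem, the infimum equals $\int\sigma_AF\,dm$ for some $F$ with $|F|\leq1$ and $\int F\,Vb\,dm=0$ for all $b$. By completeness $b\circ g_t$ is again in $C_c^\infty(T^1M)$, so $\int F\,(b\circ g_t)\,dm$ has derivative zero in $t$. Therefore $F$ is invariant, and the infimum is at most $\|\sigma_A\|_*$.
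\end{proof}

\section{The equivalence of classical and quantum ergodicity}

\subsection{The ratio theorem}
If the flow is ergodic, Theorem \ref{thm:upper} shows that every expansion is quantum ergodic. Theorem \ref{thm:main} is then a consequence of the next lemma. Its statement about open sets follows by approximating their indicator functions from above and below.

\begin{lemma}
An expansion is quantum ergodic if and only if the ratios in Theorem \ref{thm:main} converge as stated outside a set of density zero.
\end{lemma}

\begin{proof}
Fix $w\in C_c^\infty(M)$ with $w\geq0$ and $\int w=1$, and put $N=\la w\psi,\psi\ra$. Suppose that the ratios converge and that $\int\sigma_A\,dm=0$. Then $|\la A\psi,\psi\ra|$ is always at most $C\|\chi\psi\|^2$, and it is $o(N)$ outside $E$. Hence $\D_\Lambda(A)\to0$.

Conversely, suppose that the expansion is quantum ergodic. Choose cutoffs $\chi_l$ such that the sets $K_l=\{\chi_l=1\}$ exhaust $M$ and $K_{l+1}$ is a neighborhood of $\supp\chi_l$. Choose a sequence $A_i\in\Psi^0$ that contains every $\chi_l^2$ and has the following property. For each $l$, the symbols of the $A_i$ supported in $K_l\times K_l$ are uniformly dense among the symbols of all operators in $\Psi^0$ supported there. Put
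$$
e_i=\Big|\la A_i\psi,\psi\ra-N\int\sigma_{A_i}\,dm\Big|,\qquad E_j=\{\omega:\ N\leq j(e_1+\cdots+e_j)\}.
$$
By assumption $\int_{\lambda\leq\Lambda}e_i\,d\rho=o(\Lambda^n)$. So there are $\Lambda_j$ increasing to infinity with $\int_{E_j\cap\{\lambda\leq\Lambda\}}N\,d\rho\leq\Lambda^n/j$ for $\Lambda\geq\Lambda_j$. Define
$$
E=\bigcup_j\big(E_j\cap\{\Lambda_j\leq\lambda<\Lambda_{j+1}\}\big).
$$
The sets $E_j$ increase, so $\int_{E\cap\{\lambda\leq\Lambda\}}N\,d\rho=o(\Lambda^n)$. If $A_i=\chi_l^2$, then $\|\chi_l\psi\|^2\leq N\int\chi_l^2+e_i$. It follows that $E$ has density zero. As $\lambda\to\infty$ outside $E$, we have $N>0$ and $e_i/N\to0$ for each $i$.

Now let $A\in\Psi^0$ be supported in $K_l\times K_l$ and let $\eps>0$. By (P1) we can write $A=A_i+R_0+S$, where $\|R_0\|\leq\eps$, $S$ is smoothing, and both are supported in $K_{l+1}\times K_{l+1}$. Since $S\psi=\lambda^{-2}S\Delta\psi$,
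$$
|\la(A-A_i)\psi,\psi\ra|\leq(\eps+O(\lambda^{-2}))\|\chi_{l+1}\psi\|^2 .
$$
Divide by $N$, let $\lambda\to\infty$ outside $E$, and then let $\eps\to0$. This gives $\la A\psi,\psi\ra/N\to\int\sigma_A\,dm$. The same holds for $B$, and we take the quotient.
\end{proof}

\subsection{The quasimode bases}
The bound of Theorem \ref{thm:upper} is attained on every manifold.

\begin{theorem}\label{thm:sharp}
For every self-adjoint $A\in\Psi^0$ there is a quasimode basis such that
$$
\limsup_{\Lambda\to\infty}\D_\Lambda(A)=\|\sigma_A\|_* .
$$
\end{theorem}

\begin{proof}
Write $a=\sigma_A$ and fix $\eps\in(0,\frac12)$. We claim that, for all large $\Lambda$, the interval $(\eps\Lambda,\Lambda]$ has a finite partition into intervals of length at most $\eps$ whose spectral projections $Q_k$ for $\sqrt\Delta$ satisfy
\begin{equation}\label{eq:claim}
\sum_k\|Q_kAQ_k\|_{\tr}\geq c_n\Lambda^n(\|a\|_*-C\eps),
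\end{equation}
where $C$ depends only on $A$.

The claim implies the theorem. Indeed, apply it with $\eps_j\to0$ and with $\Lambda_j$ so large that $\eps_j\Lambda_j>\Lambda_{j-1}$. Fill each gap $(\Lambda_{j-1},\eps_j\Lambda_j]$ with intervals of length at most $\eps_j$. In the range of each $Q_k$ take an eigenbasis of the compact self-adjoint operator $Q_kAQ_k$. Then $\D_{\Lambda_j}(A)\geq\|a\|_*-C\eps_j$.

To prove the claim, we first construct an almost invariant observable. The average $a_T=\frac1T\int_0^Ta\circ g_t\,dt$ has the same integral as $a$ against each bounded invariant function, so $\|a_T\|_{L^1}\geq\|a\|_*$. Choose a real $f_0\in C_c^\infty(T^1M)$ with $|f_0|\leq1$ and $\int a_Tf_0\,dm\geq\|a\|_*-\eps$. Then $f=\frac1T\int_0^Tf_0\circ g_{-t}\,dt$ satisfies
$$
|f|\leq1,\qquad|Vf|\leq2/T,\qquad\int af\,dm\geq\|a\|_*-\eps .
$$
Let $G\in\Psi^0$ be self-adjoint with symbol $f$. Put $Q=\Pi_\Lambda-\Pi_{\eps\Lambda}$ and $G_Q=QGQ$. By (P1) and (P2), for large $\Lambda$,
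\begin{equation}\label{eq:GQ}
\|G_Q\|\leq1+\eps,\qquad\|[\Delta,G_Q]\|\leq5\Lambda/T .
\end{equation}

Next we choose the partition at random. Let $L=\eps^2\Lambda$. For $y\in[0,L)$ and $k\in\Z$, let $Q_k^y$ be the product of $Q$ with the spectral projection of $\Delta$ for $(y+kL,y+(k+1)L]$. The corresponding intervals for $\sqrt\Delta$ have length at most $L/(2\eps\Lambda)<\eps$. For uniform $y$, two spectral values $\mu,\mu'$ of $\Delta$ fall in the same interval with probability $(1-|\mu-\mu'|/L)_+$. Let $\kappa$ be the Fej\'er kernel, the probability density with Fourier transform $(1-|s|)_+$. Comparing Hilbert-Schmidt kernels in a spectral representation of $\Delta$, we find
$$
\overline G:=\frac1L\int_0^L\sum_kQ_k^yGQ_k^y\,dy=\int_\R\kappa(t)\,e^{it\Delta/L}G_Qe^{-it\Delta/L}\,dt .
$$
By \eqref{eq:GQ},
$$
\|\overline G-G_Q\|\leq\int_\R\kappa(t)\min\Big(3,\frac{5|t|}{\eps^2T}\Big)dt .
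$$
We fix $T$, depending only on $\eps$, so that the right side is at most $\eps$. Since $\|QAQ\|_{\tr}\leq\|\chi Q\|_{\HS}\|AQ\|_{\HS}\leq C\Lambda^n$, some $y$ satisfies
\begin{equation}\label{eq:dual}
(1+\eps)\sum_k\|Q_k^yAQ_k^y\|_{\tr}\geq\Tr(QAQ\overline G)\geq\Tr(QAQGQ)-C\eps\Lambda^n .
\end{equation}

It remains to remove the middle projection in the last trace. For small $\theta>0$ let $Q'=\Pi_{(1-\theta)\Lambda}-\Pi_{(\eps+\theta)\Lambda}$. By \eqref{eq:Weyl}, $\|G(Q-Q')\|_{\HS}^2\leq(C_G\theta+o(1))\Lambda^n$. The spectral sets of $\Delta$ that correspond to $Q'$ and to $1-Q$ are at distance at least $\eps\theta\Lambda^2$. Hence, by (P2),
$$
\|(1-Q)GQ'\|_{\HS}\leq\frac{\|[\Delta,G]Q'\|_{\HS}}{\eps\theta\Lambda^2}=O(\Lambda^{n/2-1}).
$$
As $\theta$ is arbitrary, $\|(1-Q)GQ\|_{\HS}=o(\Lambda^{n/2})$. Therefore
$$
\Tr(QAQGQ)=\Tr(AGQ)+o(\Lambda^n)=c_n\Lambda^n\Big((1-\eps^n)\int af\,dm+o(1)\Big).
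$$
Together with \eqref{eq:dual} this proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Both forward implications follow from Theorems \ref{thm:HTS} and \ref{thm:upper}. If the flow is not ergodic, there is a non-constant bounded real invariant function $F$. Then $\int aF\,dm\neq0$ for some real $a\in C_c^\infty(T^1M)$ of integral zero, and Theorem \ref{thm:sharp} gives a quasimode basis that is not quantum ergodic.

Now let $X$ be hyperbolic, and suppose that $\D_\Lambda(a)\to0$ for all quasimode bases and all $a\in C_c^\infty(X)$ of integral zero. By Theorem \ref{thm:sharp}, $\|a\|_*=0$ for all such $a$. So the average of any bounded invariant function over the fibers of $T^1X$ is constant almost everywhere. Apply this to the indicator function of the set of vectors whose geodesic meets a given ball. Its average is $1$ on the ball, so almost every geodesic meets the ball. Thus almost every geodesic is dense in $X$. A geodesic that escapes in both directions has a closed image of volume zero and cannot be dense. By Theorem \ref{thm:HTS}, $X$ is parabolic.
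\end{proof}

\subsection{The groups of the second kind}
Here we can follow a wave for all positive time, by Cook's method from scattering theory.

\begin{theorem}\label{thm:second}
Let $X=\HH^n/\Gamma$ with $\Gamma$ of the second kind. Then there are an eigenfunction expansion of $X$ and a function $a\in C_c^\infty(X)$ of integral zero such that $\liminf_{\Lambda\to\infty}\D_\Lambda(a)>0$.
\end{theorem}

\begin{proof}
Near a point of the domain of discontinuity choose two open half-spaces $H,H'$ that embed disjointly in $X$. Let
$$
\K=\{v\in L^2(X):\ \|e^{-it\Delta}v\|_{L^2(X\setminus H)}\to0\text{ as }t\to+\infty\},
$$
and define $\K'$ from $H'$ in the same way. These subspaces are closed, mutually orthogonal, and invariant under $e^{it\Delta}$ for all real $t$.

Fix a non-zero $\varphi\in C_c^\infty((0,1))$ with $0\leq\varphi\leq1$. Let $k_z$ and $k_z^0$ be the kernels of $\varphi(\Delta/\Lambda^2)$ on $X$ and on $\HH^n$, with one variable fixed at $z$. The number $W=\|k_z^0\|^2$ does not depend on $z$, and $W\asymp\Lambda^n$. By Lemma A.2, $\|k_z\|^2=(1+o(1))W$ locally uniformly in $z$. We claim that there is a closed ball $O\subset H$ such that
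\begin{equation}\label{eq:near}
\dist(k_z,\K)^2\leq W/4\qquad\text{for all }z\in O\text{ and all large }\Lambda .
\end{equation}

Assume this, and let $O'\subset H'$ be the corresponding ball for $\K'$. Take smooth functions $w,w'\geq0$ of integral one supported in $O,O'$, and put $a=w-w'$. The orthogonal projection $\pi_\K k_z$ has squared norm at least $(\frac34-o(1))W$ for $z\in O$, and at most $\frac14W$ for $z\in O'$. For the expansion adapted to $\K$ in Lemma A.1,
$$
\int_{\Omega_1}\varphi(\lambda^2/\Lambda^2)^2\la a\psi,\psi\ra\,d\rho=\int_Xa(z)\|\pi_\K k_z\|^2\,dz\geq(\tfrac12-o(1))W .
$$
This gives the theorem.

To prove \eqref{eq:near}, use the upper half-space model with points $x=(x',y)$, $y>0$, and with $H=\{|x|<3\}$. Put $P(x,\xi)=y/|x-\xi|^2$ for $\xi\in\R^{n-1}$, and let $q=(n-1)/2$. Normalize Lebesgue measure so that $\int P(x,\xi)^{n-1}d\xi=1$. By the Plancherel theorem for $\HH^n$ \cite[Chapter III]{Helgason}, the map
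$$
J\alpha(x)=\int_0^\infty\!\!\int_{\R^{n-1}}\alpha(s,\xi)P(x,\xi)^{q+is}\,d\xi\,\nu(s)\,ds
$$
is unitary from $L^2(\nu\,ds\,d\xi)$ onto $L^2(\HH^n)$ and carries multiplication by $q^2+s^2$ to $\Delta$. The Plancherel density satisfies $\nu^{(j)}(s)=O(s^{n-1-j})$ for $s\geq1$. We have $k_z^0=J\alpha_z$, where
$$
\alpha_z(s,\xi)=\varphi\big((q^2+s^2)/\Lambda^2\big)P(z,\xi)^{q-is}.
$$

Let $I_z=\{\xi:P(z,\xi)\geq e\}$. For $z$ close to the boundary point $0$, this set lies in the unit ball and $\int_{I_z}P(z,\xi)^{n-1}d\xi\geq\frac45$. Choose $O\subset\{|x|<1\}$ consisting of such points. For $z\in O$ set
$$
u(t)=J\big(e^{-it(q^2+s^2)}1_{I_z}(\xi)\,\alpha_z\big).
$$
Then $i\partial_tu=\Delta u$ on $\HH^n$ and $\|u(0)-k_z^0\|^2\leq W/5$.

If $2\leq|x|\leq3$ and $\xi\in I_z$, then $P(x,\xi)\leq\min(1,y)$. For $t\geq0$ the phase
$$
-ts^2+s\log\big(P(x,\xi)/P(z,\xi)\big)
$$
therefore has $s$-derivative at most $-(1+2ts)$. On the support of $\alpha_z$ we have $s\asymp\Lambda$, so each integration by parts in $s$ gains a factor $\Lambda^{-1}(1+t\Lambda)^{-1}$. Hence
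$$
|u(t,x)|+|\nabla u(t,x)|\leq C\,y^q\,\Lambda^{-1}(1+t)^{-2}\qquad(2\leq|x|\leq3,\ t\geq0).
$$
Let $\eta$ be a smooth function of $|x|$ with values in $[0,1]$, equal to $1$ for $|x|\leq2$ and to $0$ for $|x|\geq\frac52$. In the hyperbolic metric $|\nabla\eta|+|\Delta\eta|\leq Cy$, and the volume element is $y^{-n}dx'dy$. Consequently
$$
\|[\Delta,\eta]u(t)\|\leq C\Lambda^{-1}(1+t)^{-2}.
$$

Regard $\eta u(t)$ as a function on $X$. The derivative of $e^{it\Delta}\eta u(t)$ in $L^2(X)$ is $ie^{it\Delta}[\Delta,\eta]u(t)$. Thus $e^{it\Delta}\eta u(t)$ has a limit $v$ as $t\to+\infty$, and $\|v-\eta u(0)\|=O(\Lambda^{-1})$. Since $\|e^{-it\Delta}v-\eta u(t)\|\to0$, we have $v\in\K$. Finally, $\|k_z-\eta k_z^0\|=O(\Lambda^{-1})$ by Lemma A.2. So $\|k_z-v\|\leq\sqrt{W/5}+O(\Lambda^{-1})$ uniformly on $O$, which proves \eqref{eq:near}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symmetric}]
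If the group is of the second kind, apply Theorem \ref{thm:second}. If it is of the first kind, the geodesic flow is ergodic and Theorem \ref{thm:upper} applies. For the surfaces, ergodicity and the criterion \eqref{eq:series} come from Theorems \ref{thm:HTS} and \ref{thm:PS}. A hyperbolic $3$-manifold with finitely generated fundamental group is topologically tame, by Agol \cite{Agol} and Calegari-Gabai \cite{CG}. Canary \cite{Canary} proved that a tame hyperbolic $3$-manifold whose limit set is the whole sphere has ergodic geodesic flow.
\end{proof}

\section{The rate of equidistribution via the Poincar\'e series}

\subsection{The hyperbolic manifolds}
Let $X=\HH^n/\Gamma$ and let $a\in C_c^\infty(X)$ have integral zero. We view $a$ as a function on $T^1X$ and put $a_T=\frac1T\int_0^Ta\circ g_t\,dt$ for $T\geq1$. Constants may depend on $X$, $o$ and $a$, but not on $T$. We will use the variational formula
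\begin{equation}\label{eq:var}
\la(\Delta+\eps)^{-1}w,w\ra=\sup_{0\neq u\in H^1(X)}\frac{|\la w,u\ra|^2}{\|\nabla u\|^2+\eps\|u\|^2}.
\end{equation}
Three lemmas precede the proof of Theorem \ref{thm:rate}.

\begin{lemma}\label{lem:green}
Fix a non-zero $w\in C_c^\infty(X)$ with $w\geq0$. Then $Z(T)\asymp\la(\Delta+\frac1T)^{-1}w,w\ra$. In particular $Z(T)\leq CT$, and $Z(KT)\leq CKZ(T)$ for $K\geq1$.
\end{lemma}

\begin{proof}
Let $s=n-1+1/T$ and $\eps=s(s-n+1)=s/T$. The kernel of $(\Delta+\eps)^{-1}$ on $\HH^n$ is positive and bounded by the Green's function of $\HH^n$. At distance $d\geq1$ it is comparable to $e^{-sd}$, uniformly for $s\in[n-1,n]$. The kernel on $X$ is its sum over $\Gamma$, so $\la(\Delta+\eps)^{-1}w,w\ra\asymp Z(T)$. By the spectral theorem, dividing $\eps$ by $K\geq1$ increases this quantity by a factor of at most $K$. All assertions follow.
\end{proof}

\begin{lemma}\label{lem:L2}
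We have $\|a_T\|_{L^2}^2\leq C/T$.
\end{lemma}

\begin{proof}
The mean over spheres of radius $t$ multiplies an eigenfunction on $\HH^n$ with eigenvalue $\mu=\alpha(n-1-\alpha)$ by the spherical function
$$
\Phi_\mu(t)=\int_{S^{n-1}}(\cosh t+\theta_1\sinh t)^{-\alpha}\,d\theta,
$$
where $d\theta$ has mass one. If $\nu_a$ is the spectral measure of $a$ for $\Delta$, it follows that $\int(a\circ g_t)\bar a\,dm=\int\Phi_\mu(t)\,d\nu_a(\mu)$.

We have $\cosh t+\theta_1\sinh t\geq e^t(1+\theta_1)/2$, and $(1+\theta_1)^{-1/4}$ is integrable. For $0\leq\alpha\leq\frac14$ this gives $\Phi_\mu(t)\leq Ce^{-\alpha t}$, and here $\alpha\geq\mu/(n-1)$. For the remaining $\mu\geq0$ we can take $\frac14\leq\operatorname{Re}\alpha\leq\frac{n-1}2$. As a function of real $\alpha$, the integral defining $\Phi_\mu(t)$ is convex and symmetric about $\frac{n-1}2$. So $|\Phi_\mu(t)|\leq Ce^{-t/4}$ for these $\mu$. Altogether,
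$$
\|a_T\|_{L^2}^2\leq\frac2T\int\!\!\int_0^\infty|\Phi_\mu(t)|\,dt\,d\nu_a(\mu)\leq\frac CT\int\Big(1+\frac1\mu\Big)d\nu_a(\mu).
$$
Since $\int a=0$, the Poincar\'e inequality on a smooth connected compact domain containing $\supp a$ gives $|\la a,u\ra|\leq C\|\nabla u\|$. By \eqref{eq:var} with $\eps\to0$, the last integral is finite.
\end{proof}

\begin{lemma}\label{lem:support}
The set $S_T$ of unit vectors whose forward geodesic segment of length $T$ meets $\supp a$ satisfies $m(S_T)\leq CT/Z(T)$.
\end{lemma}

\begin{proof}
Let $s=n-1+1/T$ and $U(x)=\sum_\gamma e^{-sd(x,\gamma o)}$. This function descends to $X$, and
$$
\int_XU=\int_{\HH^n}e^{-sd(x,o)}dx\leq CT,\qquad U\geq cZ(T)\ \text{ on }\supp a .
$$
Fix $x\in\HH^n$ and use the ball model centered at $x$, with $P(y,\xi)=(1-|y|^2)/|y-\xi|^2$. Let $\xi_\gamma$ be the endpoint of a ray from $x$ through $\gamma o$. The function $\log P(\cdot,\xi_\gamma)$ is $1$-Lipschitz and takes the value $d(x,\gamma o)$ at $\gamma o$. Hence
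$$
e^{-d(y,\gamma o)}\leq e^{-d(x,\gamma o)}P(y,\xi_\gamma)\qquad\text{for all }y\in\HH^n .
$$
If $d(x,y)\leq T$, then $P(y,\xi)^{1/T}\leq e$. Raising the inequality to the power $s$ and summing, we get
$$
U(y)\leq e\int_{S^{n-1}}P(y,\xi)^{n-1}d\mu_x(\xi),\qquad\mu_x=\sum_\gamma e^{-sd(x,\gamma o)}\delta_{\xi_\gamma}.
$$
The measure $\mu_x$ has mass $U(x)$. The kernel $P(y,\cdot)^{n-1}$ has mean one and decreases with the angle from the direction of $y$. So the integral is at most the Hardy-Littlewood maximal function of $\mu_x$ in that direction. Thus the maximal function is at least $cZ(T)/e$ in every direction at $x$ that belongs to $S_T$. By the weak type $(1,1)$ inequality, these directions have measure at most $CU(x)/Z(T)$. Integration over $X$ finishes the proof.
\end{proof}

Since $a_T$ vanishes outside $S_T$, Lemmas \ref{lem:L2} and \ref{lem:support} give
\begin{equation}\label{eq:L1rate}
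\|a_T\|_{L^1}\leq m(S_T)^{1/2}\|a_T\|_{L^2}\leq CZ(T)^{-1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
We may assume that $\Lambda$ is large. Put $h=1/\Lambda$ and $T=c_0\log\Lambda$, with $c_0>0$ to be chosen. Fix $\vartheta\in C_c^\infty((-1,1))$ equal to $1$ near $0$. For $f\in C_c^\infty(T^*X)$ define
\begin{equation}\label{eq:Op}
\Op(f)u(x)=\frac1{(2\pi h)^n}\int_{T_xX}\int_{T_x^*X}e^{-i\xi(v)/h}f(x,\xi)\,\vartheta(h^{-1/2}|v|)\,u(\exp_xv)\,d\xi\,dv .
\end{equation}
This quantization is linear in $f$ and commutes with local isometries. Its kernel is supported within distance $h^{1/2}$ of the diagonal.

Let $b=-\int_0^T(1-t/T)\,a\circ g_t\,dt$, so that $a=a_T+Vb$. Let $p=|\xi|^2$ and fix $\varphi\in C_c^\infty((0,\infty))$ equal to $1$ near $[\frac14,1]$. Extend $a_T$ and $b$ homogeneously of degree $0$ and put
$$
f_0=a\,\varphi(p),\qquad f_1=a_T\,\varphi(p),\qquad f_2=\frac{b\,\varphi(p)}{2|\xi|}.
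$$
Then $f_0=f_1+\{p,f_2\}$. The symbols $f_1$ and $f_2$ are supported over a ball $B_T\subset X$ of radius $T+C$ with fixed center. Their derivatives of any fixed order are bounded by $e^{O(T)}$.

The injectivity radius on $B_T$ is at least $\iota=ce^{-(n-1)T}$. Indeed, volume comparison gives $\vol B(x,1)\geq c'e^{-(n-1)T}$ for $x\in B_T$. If there is a geodesic loop of length $l<1$ at $x$, its powers show that every point of $B(x,1)$ has at least $1/l$ lifts in a ball of radius $2$ in $\HH^n$. Hence $\vol B(x,1)\leq Cl$.

Take a non-negative partition of unity on $B_T$ with $e^{O(T)}$ members, each supported in a ball of radius $\iota/4$ and with derivatives of any fixed order bounded by $e^{O(T)}$. Use it to split $f_1$ and $f_2$. If $c_0$ is small, then $h^{1/2}<\iota/4$. The quantization of each piece then acts inside an embedded ball, which we identify isometrically with a ball centered at $o$ in $\HH^n$. Apply Lemma A.4 to the pieces and add. The $L^1$ norms of the pieces of $f_1$ add up to $\|f_1\|_{L^1}=C\|a_T\|_{L^1}$, so
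$$
\big\|\Op(f_0)-ih[\Delta,\Op(f_2)]\big\|_{\tr}\leq Ch^{-n}\big(\|a_T\|_{L^1}+he^{CT}\big).
$$
Fix $c_0$ so small that also $e^{CT}\leq h^{-1/2}$. By \eqref{eq:comm}, the commutator has zero expectation in every $\psi$. Lemma A.1 and \eqref{eq:L1rate} now give
\begin{equation}\label{eq:f0}
\int_\Omega|\la\Op(f_0)\psi,\psi\ra|\,d\rho\leq C\Lambda^n\big(Z(T)^{-1/2}+\Lambda^{-1/2}\big).
\end{equation}

For $\tau\in[\frac14,1]$ let $G_\tau$ be a compactly supported semiclassical operator with symbol $a(1-\varphi(p))/(p-\tau)$. Then $a-\Op(f_0)-G_\tau(h^2\Delta-\tau)$ is supported in a fixed compact set and has norm $O(h)$ on $L^2$, uniformly in $\tau$. Taking $\tau=h^2\lambda^2$, we get
$$
|\la(a-\Op(f_0))\psi,\psi\ra|\leq Ch\|\chi\psi\|^2\qquad\text{for }\Lambda/2\leq\lambda\leq\Lambda .
$$
Combined with \eqref{eq:f0}, the local Weyl law and Lemma \ref{lem:green}, this yields
$$
\int_{\Lambda/2\leq\lambda\leq\Lambda}|\la a\psi,\psi\ra|\,d\rho\leq C\Lambda^nZ(\log\Lambda)^{-1/2}.
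$$
Sum this estimate over dyadic ranges between $\Lambda^{1/2}$ and $\Lambda$. The values of $Z$ that occur are comparable, by Lemma \ref{lem:green}. The frequencies below $\Lambda^{1/2}$ contribute only $O(\Lambda^{n/2})$, and the theorem follows.
\end{proof}

\subsection{The flute surfaces and the abelian covers}
Test functions in \eqref{eq:var} turn Theorem \ref{thm:rate} into explicit bounds.

\begin{corollary}\label{cor:rates}
Let $X$ be a hyperbolic manifold with any eigenfunction expansion, and let $a\in C_c^\infty(X)$ have integral zero.
\begin{enumerate}
\item If $X$ has at most linear volume growth, then $\D_\Lambda(a)=O((\log\Lambda)^{-1/4})$.
\item If $X$ has at most quadratic volume growth, then $\D_\Lambda(a)=O((\log\log\Lambda)^{-1/2})$.
\item If $X$ is a flute surface with arbitrary twists and $\ell_k\leq\theta\log k+C$, where $0\leq\theta<2$, then $\D_\Lambda(a)=O((\log\Lambda)^{-\beta})$ for every $\beta<\frac{2-\theta}{8-2\theta}$.
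\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:green} and \eqref{eq:var}, every $u\in H^1(X)$ that equals $1$ on a fixed ball satisfies
$$
Z(T)^{-1}\leq C\big(\|\nabla u\|^2+\|u\|^2/T\big).
$$
Let $r$ be the distance from a base point. In case (1), let $u$ decrease linearly in $r$ from $1$ to $0$ on $[\sqrt T,2\sqrt T]$. This gives $Z(T)\geq c\sqrt T$. In case (2), let $u$ decrease linearly in $\log r$ on $[1,T^{1/4}]$. This gives $Z(T)\geq c\log T$.

In case (3), fix $\theta'\in(\theta,2)$. The standard collars of the cuffs are disjoint, and the $k$-th has modulus
$$
\frac2{\ell_k}\arctan\frac1{\sinh(\ell_k/2)}\geq ck^{-\theta'/2}.
$$
Let $u$ decrease from $1$ to $0$ across the first $N$ collars. We take it harmonic in each collar, with drop proportional to the modulus, and constant between collars. Then $\|\nabla u\|^2$ is the reciprocal of the sum of the moduli, so it is at most $CN^{\theta'/2-1}$. Each pair of pants has area $2\pi$, so $\|u\|^2\leq CN$. The choice $N\asymp T^{2/(4-\theta')}$ gives $Z(T)\geq cT^{(2-\theta')/(4-\theta')}$.
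\end{proof}

\section*{Appendix}

The following facts are classical in substance. We include proofs to show that they need no assumption on $M$ at infinity. Elliptic regularity and the Sobolev embedding imply that $B(1+\Delta)^{-N}$ is Hilbert-Schmidt for $B\in\Psi^k$ and large $N$. We use this without further comment.

\medskip
\noindent{\bf Lemma A.1.} {\it Every expansion satisfies \eqref{eq:HS}. It also satisfies
$$
\int_\Omega|\la R\psi,\psi\ra|\,d\rho\leq\|R\|_{\tr}
$$
for every trace class operator $R$ with compactly supported kernel.

Expansions exist. Moreover, let $\K\subset L^2(M)$ be a closed subspace invariant under all $e^{it\Delta}$. Then there are an expansion and a set $\Omega_1\subset\Omega$ such that
$$
\int_{\Omega_1}\varphi(\lambda^2)^2\la a\psi,\psi\ra\,d\rho=\int_Ma(z)\|\pi_\K k_z\|^2\,dz
$$
for all $a\in C_c^\infty(M)$ and real $\varphi\in C_c^\infty(\R)$, where $k_z$ is the kernel of $\varphi(\Delta)$ at $z$.}

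\begin{proof}
The map $\F f(\omega)=\la f,\psi_\omega\ra$ extends to an isometry $L^2(M)\to L^2(\rho)$, given by the same formula on compactly supported $f$. On the core $C_c^\infty(M)$ it intertwines $\Delta$ with multiplication by $\lambda^2$. Hence it intertwines their resolvents, and so all bounded Borel functions of these operators. For an orthonormal basis $e_j\in C_c^\infty(M)$ we have $\|B\psi\|^2=\sum_j|\F B^*e_j|^2$. Integration over $\{\lambda\leq\Lambda\}$ gives $\sum_j\|\Pi_\Lambda B^*e_j\|^2$, which is \eqref{eq:HS}.

Write $R=\sum_js_j\la\cdot,u_j\ra v_j$, where $s_j>0$ are the singular values and $u_j,v_j$ are unit vectors supported in a compact set. Then $|\la R\psi,\psi\ra|\leq\sum_js_j|\F u_j||\F v_j|$, and the integral of this is at most $\sum_js_j$.

The spectral theorem, applied on $\K$ and on $\K^\perp$, gives a unitary map $\F:L^2(M)\to L^2(\Omega_1\sqcup\Omega_2,\rho)$ that carries $\K$ onto $L^2(\Omega_1)$ and $\Delta$ to multiplication by a function $\lambda^2$. Each $\F\Pi_\Lambda\chi$ is Hilbert-Schmidt and so has an $L^2$ kernel. These kernels define a measurable family $\psi_\omega\in L^2_{\rm loc}(M)$ with $\F f(\omega)=\la f,\psi_\omega\ra$ for compactly supported $f$. Testing against a countable dense subset of $C_c^\infty(M)$ shows that $\Delta\psi_\omega=\lambda_\omega^2\psi_\omega$ outside a null set, which we discard. The $\psi_\omega$ are then smooth. For $a\geq0$, both sides of the last identity equal $\|\pi_\K\varphi(\Delta)\sqrt a\|_{\HS}^2$. The general case follows by linearity.
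\end{proof}

\noindent{\bf Lemma A.2.} {\it Let $\varphi\in C_c^\infty(\R)$ and $r>0$. There is a decomposition $\varphi(h^2\Delta)=F_h(\Delta)+R_h(\Delta)$, $0<h\leq1$, with functions $F_h,R_h$ independent of $M$ and with the following properties. The kernel of $F_h(\Delta)$ at $z$ is supported in $B(z,r)$ and depends only on the metric there. The kernel of $R_h(\Delta)$ at $z$ has $L^2$ norm $O(h^\infty)$, locally uniformly in $z$, and $\|\chi R_h(\Delta)\chi\|_{\tr}=O(h^\infty)$.}

\begin{proof}
Write $\varphi(h^2s^2)=\int h^{-1}\phi(t/h)\cos(ts)\,dt$ with $\phi$ a Schwartz function. Define $F_h(s^2)$ by inserting a smooth cutoff in $t$ that is supported in $(-r,r)$ and equals $1$ near $0$. The assertion about $F_h$ is the finite propagation speed of $\cos(t\sqrt\Delta)$ (see \cite{CGT}). Integration by parts gives $|R_h(\mu)|\leq C_Nh^N(1+\mu)^{-N}$ for every $N$. The assertions about $R_h$ follow by elliptic regularity.
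\end{proof}

\noindent{\bf Proposition A.3.} {\it The local Weyl law \eqref{eq:Weyl} holds on every complete manifold.}

\begin{proof}
The law is classical on closed manifolds (see \cite{CdV,Zworski}). Embed a neighborhood of the support of $A$ isometrically in a closed manifold. By Lemma A.2, the values of $\Tr(A\varphi(h^2\Delta))$ on the two manifolds differ by $O(h^\infty)$. Hence, on $M$,
$$
h^n\Tr(A\varphi(h^2\Delta))\longrightarrow c_n\int\sigma_A\,dm\int_0^\infty\varphi(s^2)\,ns^{n-1}ds .
$$
If $A=B^*B$, the trace is monotone in $\varphi$. We then obtain \eqref{eq:Weyl} by approximating the indicator function of $[0,1]$ from above and below on $[0,\infty)$. A general $A=\chi A$ is a linear combination of operators $B^*B$, by polarization.
\end{proof}

\noindent{\bf Lemma A.4.} {\it Let $\Op$ be the quantization \eqref{eq:Op} on $\HH^n$. There are $C$ and $N$ such that all smooth $f$ supported in a fixed compact subset of $T^*\HH^n$ satisfy
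\begin{gather*}
\|\Op(f)\|_{\tr}\leq Ch^{-n}\big(\|f\|_{L^1}+h\|f\|_{C^N}\big),\\
\big\|ih[\Delta,\Op(f)]-\Op(\{p,f\})\big\|_{\tr}\leq Ch^{1-n}\|f\|_{C^N}.
\end{gather*}}

\begin{proof}
All remainders below are linear in $f$ and controlled by finitely many of its derivatives. The $\xi$-integral in \eqref{eq:Op} is a Schwartz function of $v/h$. Replacing $\vartheta(h^{-1/2}|v|)$ by $\vartheta(|v|)$ therefore changes the kernel by $O(h^\infty)$ in $C^\infty$, within a fixed compact set.

In global coordinates $\exp_x^{-1}y=L(x,y)(y-x)$, where $L(x,x)$ is the identity. A linear change of the variable $\xi$ near the diagonal shows that $\Op(f)$ is a semiclassical operator on $\R^n$ whose symbol is $f+O(h)$ in the Schwartz class. This remains true after conjugation by the square root of the volume density. By the symbol calculus \cite[Chapters 4 and 9]{Zworski}, the operator in the second estimate has symbol $O(h)$ in that class. An operator whose symbol is bounded in the Schwartz class has trace norm $O(h^{-n})$ \cite[Chapter 9]{DS}. This proves the second estimate.

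For the first, compare $\Op(f)$ with the anti-Wick operator $(2\pi h)^{-n}\int f(x,\xi)\,\pi_{x,\xi}\,dx\,d\xi$, where $\pi_{x,\xi}$ is the rank one projection onto the Gaussian coherent state at $(x,\xi)$. Its symbol is also $f+O(h)$ \cite[Chapter 13]{Zworski}, and its trace norm is at most $(2\pi h)^{-n}\|f\|_{L^1}$.
\end{proof}

\end{document}
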